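# A Sublinear-Time $n^{o(1)}$-Approximation for LCS Distance and Edit Distance

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how quickly one can estimate the number $k$ of letters that a longest common subsequence (LCS) of two strings of length $n$ leaves unmatched. Up to a factor of two, this is their edit distance. Both the LCS length and the edit distance now have subpolynomial approximations in almost-linear time, so the next question is how much of that time is needed.

Truly sublinear algorithms with a subpolynomial approximation ratio were known only for $k\le n^{1/2-\Omega(1)}$. For larger distances, every polynomial saving in time has cost a polynomial factor in the ratio, ever since the work of Batu et al. [STOC'03].

We give an $n^{o(1)}$-approximation that runs in time $n^{1+o(1)}/\sqrt k$. Our result (1) is truly sublinear for every $k\ge n^{\Omega(1)}$ and takes the almost optimal time $n^{1/2+o(1)}$ for $k=\Theta(n)$, (2) determines the time complexity of the gap problem of Batu et al. up to subpolynomial factors, and (3) improves to the almost optimal time $n^{1+o(1)}/k$ if one string is preprocessed in almost-linear time.

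## 1 Introduction

Let $L(x,y)$ be the length of a longest common subsequence of the strings $x$ and $y$. Their *LCS distance*
$$\Delta(x,y):=|x|+|y|-2L(x,y)$$
is the least number of insertions and deletions that turn $x$ into $y$. It lies between the edit distance and twice the edit distance, so all our results apply to both measures. Dynamic programming computes these quantities in quadratic time [WF74], and the Strong Exponential Time Hypothesis excludes a polynomial improvement [BI15, ABW15, BK15].

Approximation is much faster. For the LCS length, the ratio achievable in linear time went from $n^{0.498}$ [HSSS19] to $\widetilde O(n^{0.4})$, due to Bringmann, Cohen-Addad, and Das [BCD21], and then to $n^{o(1)}$ [Nos21, ANSS22]. An approximation scheme with slightly subquadratic running time is also known [MR26]. For edit distance, a long line of work [AO12, AKO10, CDGKS18, AN20] has led to an approximation scheme in almost-linear time [OAI26].

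Less is known below linear time. Here the standard formulation is the *$(k,K)$-gap problem*: given random access to $x$ and $y$, accept if $\Delta(x,y)\le k$ and reject if $\Delta(x,y)>K$. Batu et al. [BEK+03] considered $k=n^\beta$ and $K=\Theta(n)$. They achieved time $\widetilde O(n^{\max\{\beta/2,\,2\beta-1\}})$ and proved a lower bound of $\Omega(n^{\beta/2})$, leaving a gap for every $\beta>2/3$. After further progress [AO12, GKS19, KS20], Goldenberg, Kociumaka, Krauthgamer, and Saha [GKKS22] showed that $\widetilde O(n\sqrt k/K)$ *queries* suffice for $K=k^c$ and any constant $c>1$. For $c<1.5$, however, their running time is $\widetilde O(nk^2/K^2)$, which approaches $n$ as the gap narrows.

Bringmann, Cassis, Fischer, and Nakos [BCFN22a] were the first to handle a subpolynomial gap in truly sublinear time. The best bound of this kind is $O(n/k+k^{2+o(1)})$, by Bringmann, Cassis, Fischer, and Kociumaka [BCFK24], who raised the problem of covering a larger range of $k$. Their bound gives nothing for $k\ge\sqrt n$. Even when one string is preprocessed, the best known query time is $(n/k+k)\,n^{o(1)}$ [BCFN22b].

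### 1.1 Our Contribution

We remove the additive polynomial in $k$ from these bounds.

**Theorem 1.** *For every constant $\varepsilon>0$ there is a randomized algorithm that solves the $(k,K)$-gap problem with high probability in time $O(n^{1+\varepsilon}\sqrt k/K)$, for all $k\ge1$ and $n^\varepsilon k\le K\le 2n$.*

**Corollary 2.** *For every constant $\varepsilon>0$, an $n^\varepsilon$-approximation of $\Delta=\Delta(x,y)$ can be computed with high probability in time $O(n^{1+\varepsilon}/\sqrt{\Delta+1})$.*

The main ingredient is a text index whose queries read only a small part of the pattern. A *window* of a string is a substring, specified by its position.

**Theorem 3.** *Fix a constant $\varepsilon>0$. Given a string $y$ of length at most $n$ and a power of two $\ell\le|y|$, we can build in time $O(n^\varepsilon|y|)$ a data structure for the following queries. Given random access to a string $u$ of length $\ell$ and a number $t>0$, it returns in time $O(n^\varepsilon(1+\ell/t))$ either a length-$\ell$ window $z$ of $y$ or $\bot$. For every fixed query, with high probability,*

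- *a returned window satisfies $\Delta(u,z)\le t$, and*
- *the answer is not $\bot$ if some length-$\ell$ window of $y$ has distance at most $t/n^\varepsilon$ from $u$.*

Letting $\varepsilon$ tend to zero slowly enough replaces every factor $n^\varepsilon$ by $n^{o(1)}$. These results improve on earlier work in three ways.

1. A subpolynomial approximation takes truly sublinear time for all distances $n^{\Omega(1)}$. For distance $\Theta(n)$ the time drops from $n^{1-o(1)}$ to $n^{1/2+o(1)}$, which is almost optimal.
2. The $(n^\beta,\Theta(n))$-gap problem takes time $n^{\beta/2+o(1)}$ for every $\beta<1$. This matches the lower bound of [BEK+03].
3. After preprocessing one string in time $n^{1+o(1)}$, the $(k,kn^{o(1)})$-gap problem takes time $n^{1+o(1)}/k$. This is the case $\ell=|y|$ of Theorem 3. It is almost optimal for every $k$, since even for $y=0^n$ one needs $\Omega(n/K)$ queries to $x$.

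We do not claim that Theorem 1 is optimal for all parameters. For a subpolynomial gap and $k<n^{0.4}$ the algorithm of [BCFK24] is faster, and the two together take time $(n/k+n^{0.8})\,n^{o(1)}$. Our ratio refers to $\Delta$; we do not improve the multiplicative approximation of $L$.

## 2 Technical Overview

Precision sampling [AKO10] reduces the gap problem to comparing a few blocks of $x$ with many shifted windows of $y$. Each block $v$ comes with a *tolerance* $\tau$, the additive error that we can afford on it. It has about $k/\tau$ relevant shifts, and the *weights* $|v|/\tau$ sum to about $n/K$.

We stop this reduction at $\tau\approx\sqrt k$ and exchange the roles of the strings. We read $v$ completely, index it by Theorem 3, and use the windows of $y$ as queries. Indexing costs about $|v|=\sqrt k\cdot|v|/\tau$. There are about $\sqrt k$ queries, each of cost $|v|/\tau$. Summing over the blocks gives Theorem 1.

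We build the index by induction on the pattern length, increasing it by a small polynomial factor $B$ in each step. An index for length $\ell/B$ lets us compare a block of the pattern $u$ with any *given* window of $y$ in time $\mathrm{poly}(B)$. The difficulty is to find the right window among $n$ possibilities.

A locality-sensitive hash value of $u$, which we call a *signature*, would identify this window. Computing it appears to require all of $u$. However, our signatures can be assembled from pieces. If a block is cut into $b\ll B$ children, and for each child we know some similar window of $y$, then the signature of the block can probably be read off from precomputed tables.

The query algorithm maintains a bucket of windows that contains the desired one. It samples from the bucket and stops if a sample is close to $u$. Otherwise it walks down a hierarchy of blocks until it finds one that is far from the samples while its children are close to them. At the bottom it uses the shorter index instead. Since the children are close, we can assemble the signature of the block. Since the block is far, few windows in the bucket share this signature. The bucket therefore shrinks by a polynomial factor. A constant number of rounds suffices, which lets us store all possible buckets in advance.

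**Comparison with Previous Approaches.** The tolerance tree of Section 4.2 is a decision version of precision sampling [AKO10, AKO11, BCFN22a]. Our signatures adapt the sets of shifted substrings of Ostrovsky and Rabani [OR07], using min-hashing [Bro97]. Andoni and Onak [AO12] showed how to process all windows in almost-linear time. Balancing the shifts between the two strings to obtain a square root goes back to [BEK+03]. The alternative between finding a close sample and shrinking the search space is familiar from nearest neighbor search [Ind01] and from [CDGKS18]. The new ingredient is the descent that finds a block whose signature is both rare and cheap to compute.

**Organization of the Paper.** Section 3 fixes notation. Section 4 develops the tolerance tree and the signatures. Section 5 derives Theorem 1 from Theorem 3 and then proves Theorem 3.

## 3 Preliminaries

We use a word RAM in which a letter fits into a word of $O(\log n)$ bits, and we assume that $n$ is sufficiently large. The notation $\widetilde O$ hides factors $(\log n)^{O(1)}$, where the exponent may depend on our constants. "With high probability" (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$. Throughout, $\kappa=\Theta(\log n)$ is an integer with a sufficiently large hidden constant.

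All recursions have constant depth. All subroutines are called polynomially often, on windows of fixed strings and with one of polynomially many parameter values. We may draw the coins for every potential call in advance. By a union bound, w.h.p. all potential calls are then correct, so choosing calls adaptively does no harm. Time bounds that hold w.h.p. can be enforced by aborting.

**String Notation.** The function $\Delta$ is a metric and satisfies $\Delta(uu',ww')\le\Delta(u,w)+\Delta(u',w')$. Two equally long windows of one string whose starting positions differ by $s$ have distance at most $2s$. Appending the same suffix to both strings preserves $\Delta$, so by implicit padding we may assume that $n$ is a power of two.

Let $|u|=|w|$ and let $v$ be a window of $u$, which we call a *block*. The *offset* of a length-$|v|$ window of $w$ is its starting position in $w$ minus that of $v$ in $u$. Rounding an offset towards zero keeps the window inside $w$.

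**Alignments.** We use two standard facts.

**Lemma 4.** *Let $|u|=|w|$.*

*(a) There are costs $e(v)\ge0$ for the blocks $v$ of $u$, additive over adjacent blocks, with $e(u)=\Delta(u,w)$. Each block $v$ is within distance $2e(v)$ of a length-$|v|$ window of $w$ whose offset has absolute value at most $\Delta(u,w)$.*

*(b) Call it a move to replace $P\sigma QW$ by $PQ\sigma'W$ or conversely, where $\sigma,\sigma'$ are letters. Then $\Delta(u,w)/2$ moves turn $u$ into $w$. Windows at the same positions in $u$ and $w$ have distance at most $\Delta(u,w)$.*

*Proof.* (a) An optimal alignment maps adjacent blocks to adjacent pieces of $w$. Let $e(v)$ be the distance between $v$ and its piece. Their lengths differ by at most $e(v)$, and their starting positions differ by at most the cost of the prefix before $v$. Trim or extend the piece inside $w$ to length $|v|$.

(b) Repeatedly delete an unmatched letter of $u$ and insert an unmatched letter of $w$. Inside any fixed interval of positions, a move amounts to at most one deletion and one insertion. ∎

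**Thresholds.** Distances between strings of length $\ell$ are even and at most $2\ell$. A threshold $t>0$ can thus be replaced by the largest power of two $t'\le\min\{2\ell,\max\{1,t\}\}$. Distance at most $t'$ implies distance at most $t$. Moreover, either $t'\ge t/2$, or $t'=2\ell$ and all pairs are within the threshold. We construct signatures and indexes only for these $O(\log n)$ thresholds and use them for all $t>0$, losing a factor of two.

An *$A$-test for $(v,\tau)$* takes a string $w$ of length $|v|$. W.h.p. it accepts if $\Delta(v,w)\le\tau/A$ and rejects if $\Delta(v,w)>\tau$.

## 4 Basic Tools

### 4.1 Splitting a Tolerance

**Lemma 5.** *There is $\lambda=O(\log^2n)$ such that, for any $t>0$ and $b\le n$, we can sample $t_1,\dots,t_b\in(0,t]$ in time $\widetilde O(b)$ with the following properties.*

*(a) We always have $\sum_c1/t_c\le\lambda b/t$.*

*(b) For each $c$ we have $\mathbb E[1/t_c]\le\lambda/t$.*

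*(c) For any fixed $D_1,\dots,D_b\ge0$ with $\sum_cD_c>t/2$, w.h.p. some $c$ has $D_c>t_c$.*

We call $(t_1,\dots,t_b)$ a *split* of $t$.

*Proof.* Draw $U_c\in\{1,\dots,b\}$ uniformly and independently, and set $t_c:=tU_c/(\kappa b)$. With $\lambda:=2\kappa(1+\ln n)$ we have $\mathbb E[1/t_c]\le\lambda/(2t)$, so (a) holds with probability at least $1/2$. We resample until it holds. This at most doubles probabilities and expectations, which gives (b).

Before conditioning, $\Pr[t_c<D_c]\ge\min\{1,\kappa D_c/t-1/b\}$. Hence (c) fails with probability at most $2e^{1-\kappa/2}$. ∎

### 4.2 Basic Decision Algorithm

Let $|u|$ be a power of two. A *tolerance tree* with branching $b$ has nodes $(v,\tau)$, where $v$ is a block of $u$. Its root is $(u,t)$. The *weight* of $(v,\tau)$ is $|v|/\tau$. There are three kinds of nodes.

- A node with $\tau\ge2|v|$ is *trivial* and has no children. All other nodes have weight greater than $1/2$.
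- A stopping rule declares some nontrivial nodes to be *leaves*.
- Every remaining node is *inner*. It cuts $v$ into $b_v\le b$ equal blocks $v_c$ and draws $\kappa$ independent splits of $\tau$. Each split $(\tau_c)$ contributes the children $(v_c,\tau_c)$.

We only use trees whose depth is bounded by a constant $D$. By Lemma 5(a), a child of $(v,\tau)$ has tolerance in $[\tau/(\lambda b_v),\tau]$. Also, the children together weigh at most $\kappa\lambda$ times as much as their parent. The total weight of the tree is therefore $\widetilde O(|u|/t)$.

**Lemma 6 (Basic Decision Algorithm).** *Suppose that every leaf has an $A_*$-test. There is $A=\widetilde O(A_*+b)$ such that, given $0<r\le t/A$ and a string $w$ of length $|u|$, we can w.h.p. accept if $\Delta(u,w)\le r$ and reject if $\Delta(u,w)>t$.*

*The algorithm visits each node $(v,\tau)$ at most $O(1+Ar/\tau)$ times. A visit to a leaf applies its test to a window of $w$. All other work takes time $\widetilde O(1)$ per visit.*

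*Proof.* Put $A_h:=(A_*+4b)(8\lambda)^{D-h}$ and $A:=A_0$. Give the root the *radius* $r$. If a node at depth $h$ has radius $\rho$, give its child $(v_c,\tau_c)$ the radius
$$\rho_c:=\min\{4\rho,\ \tau_c/A_{h+1}\}.$$
Thus a node $(v,\tau)$ at depth $h$ has radius $\rho\le\tau/A_h$. We visit this node with a string $w$ of length $|v|$ as follows.

1. A trivial node accepts. A leaf applies its test.
2. An inner node visits each child $(v_c,\tau_c)$ with every length-$|v_c|$ window of $w$ whose offset lies in $[-\rho,\rho]$ and is a multiple of $g_c:=\lceil\tau_c/(4A_{h+1})\rceil$.
3. It accepts if, for at least one split, every child accepts at least one window.

We show by induction from the leaves that w.h.p. a visit rejects if $\Delta(v,w)>\tau$ and accepts if $\Delta(v,w)\le\rho$. This is clear for trivial nodes and leaves.

**Soundness:** Let $\Delta(v,w)>\tau$. Let $D_c$ be the least distance from $v_c$ to an equally long window of $w$ with offset in $[-\rho,\rho]$. Then
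$$\Delta(v,w)\le\sum_c(D_c+2\rho)\le\sum_cD_c+\tau/2.$$
By Lemma 5(c), w.h.p. every split has a child with $D_c>\tau_c$. This child rejects all its windows.

**Completeness:** Let $\Delta(v,w)\le\rho$. Lemma 4(a) gives windows with offsets in $[-\rho,\rho]$ whose distances $D_c$ from the blocks $v_c$ sum to at most $2\rho$. By Markov's inequality and Lemma 5(b), a split has some $c$ with $D_c>\tau_c/(2A_{h+1})$ with probability at most
$$\sum_c2A_{h+1}D_c\lambda/\tau\le4\lambda A_{h+1}/A_h=1/2.$$
So w.h.p. some split has no such $c$. For this split, round each offset towards zero to a multiple of $g_c$. The distance becomes at most $D_c+2\min\{\rho,g_c-1\}\le\rho_c$, so every child accepts.

**Running Time:** One visit to an inner node causes at most $1+2\rho/g_c\le1+8\rho/\rho_c\le12\rho/\rho_c$ visits to a child. Hence a node $(v,\tau)$ of radius $\rho$ is visited at most $12^Dr/\rho$ times. Tolerances do not increase along a path, so $\rho\ge\min\{r,\tau/A\}$. ∎

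### 4.3 Signatures

A *signature scheme* for length $\ell$ with *distortion* $\alpha\ge1$ consists of random functions $h_R$ on strings of length $\ell$, one for each threshold $R>0$. For all fixed $u,w$ we require:

- **(S1)** $\Pr[h_R(u)\ne h_R(w)]\le\alpha\,\Delta(u,w)/R$.
- **(S2)** If $\Delta(u,w)>R$, then w.h.p. $h_R(u)\ne h_R(w)$.

The functions are defined on all strings, but we only evaluate them on windows of a text $y$. Their values are given integer names using a dictionary.

**Lemma 7 (Composing Signatures).** *Let $h'$ be a scheme for length $\mu$ with distortion $\alpha$, and let $\ell=2b\mu\le n$. There is a scheme $h$ for length $\ell$ with distortion $\widetilde O(\alpha+b^2)$ of the form*
$$h_R(u_1\cdots u_b)=\big(\varphi_{R,1}(u_1),\dots,\varphi_{R,b}(u_b)\big),\qquad |u_c|=2\mu,$$
*where all strings $z,z'$ of length $2\mu$ satisfy*
$$\Pr[\varphi_{R,c}(z)\ne\varphi_{R,c}(z')]\le\widetilde O(\alpha)\cdot\Delta(z,z')/R.\tag{1}$$
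*Given $h'$ on all windows of $y$, we can compute all $\varphi_{R,c}$ and $h_R$ on all windows of $y$ in time $\widetilde O(b|y|)$.*

It will be important that (1) does not depend on $b$.

*Proof.* For $R\ge2\ell$ use constant functions. Otherwise let $p:=\lceil R/(16b)\rceil\le\mu$.

For a multiset $M$ of $p$ values, let $M^*$ be the set of pairs $(\xi,i)$ such that $1\le i\le$ the multiplicity of $\xi$ in $M$. Fix a uniformly random order on all pairs. The *min-hash* of $M$ is the value $\xi$ in the first pair of $M^*$. Replacing $q$ elements of $M$ changes $M^*$ by at most $2q$ pairs, so it changes the min-hash with probability at most $2q/p$. Disjoint multisets always have different min-hashes.

A string $z$ of length $2\mu$ has two *groups*: its $p$ leftmost and its $p$ rightmost windows of length $\mu$. Split $R$ into $2b$ thresholds $R_{c,i}$, for $c\le b$ and $i\in\{1,2\}$. The value $\varphi_{R,c}(z)$ is a pair. Its $i$-th entry is the min-hash of the $h'_{R_{c,i}}$-values of group $i$.

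**Inequality (1):** By Lemma 4(b), corresponding windows of $z$ and $z'$ have distance at most $\Delta(z,z')$. By (S1) and Lemma 5(b), their values differ with probability at most $\alpha\lambda\Delta(z,z')/R$. So the probability in (1) is at most $4\alpha\lambda\Delta(z,z')/R$.

**Property (S1):** By Lemma 4(b) and a union bound, it suffices to consider one move. At most two blocks contain an endpoint of the move, and each changes by distance at most $2$. Every other block is unchanged or shifted by one position, which replaces at most one window in each of its groups. The signature therefore changes with probability at most
$$16\alpha\lambda/R+4b/p\le(16\alpha\lambda+64b^2)/R.$$

**Property (S2):** Let $\Delta(u,w)>R$. Let $D_{c,i}$ be the least distance between a window in group $i$ of $u_c$ and a window in group $i$ of $w_c$. The $i$-th halves of $u_c$ and $w_c$ have distance at most $D_{c,i}+4(p-1)$. Since $8b(p-1)\le R/2$, the numbers $D_{c,i}$ sum to more than $R/2$. By Lemma 5(c), w.h.p. some $D_{c,i}$ exceeds $R_{c,i}$. By (S2) for $h'$, the two corresponding multisets are then w.h.p. disjoint.

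**Running Time:** For each $R,c,i$, slide an interval of $p$ starting positions over $y$ and maintain $M^*$ in a balanced search tree. Each step removes one pair and inserts one pair. The random priority of a pair is drawn when it first appears. ∎

**Corollary 8.** *Let $a=n^{\Omega(1)}$ be a power of two. Every power-of-two length up to $n$ has a signature scheme with distortion $\widetilde O(a^2)$ that can be evaluated on all windows of $y$ in time $\widetilde O(a|y|)$.*

*Proof.* For length $1$, use the letter itself if $R<2$ and a constant otherwise. Now apply Lemma 7 a constant number of times with $b\le a$. ∎

## 5 Main Algorithm

We first derive Theorem 1 and Corollary 2 from Theorem 3. The rest of the section proves Theorem 3.

*Proof of Theorem 1 assuming Theorem 3.* Let $\eta:=\varepsilon/4$ and let $b=\Theta(n^\eta)$ be a power of two.

1. Build a tolerance tree with root $(x,K)$ and $b_v=\min\{b,|v|\}$. A nontrivial node $(v,\tau)$ is a leaf if $\tau\le\sqrt k$ or $|v|=1$.
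2. For each leaf $(v,\tau)$, apply Theorem 3 with exponent $\eta$ to the text $v$ and the length $\ell=|v|$. To test a string $w$, query $(w,\tau)$ and accept unless the answer is $\bot$.
3. Run Lemma 6 on $y$ with $r=k$.

**Approximation Guarantee:** The only length-$|v|$ window of $v$ is $v$ itself, so Step 2 provides $n^\eta$-tests. Lemma 6 applies because $A=\widetilde O(n^\eta)\le K/k$.

**Running Time:** The total weight is $\widetilde O(n/K)$. Hence there are $\widetilde O(n/K)$ nontrivial nodes and $\widetilde O(bn/K)$ nodes in all. Every node has tolerance at least $\sqrt k/(\lambda b)$, so it is visited $\widetilde O(n^{2\eta}\sqrt k)$ times.

A leaf has $\tau\le2\sqrt k$. Indexing it thus takes time $O(n^\eta\sqrt k\cdot|v|/\tau)$, and each visit takes time $O(n^\eta|v|/\tau)$. The total is $\widetilde O(n^{3\eta}\sqrt k\cdot n/K)$. ∎

*Proof of Corollary 2.* Apply Theorem 1 with exponent $\varepsilon/2$ and $k=K/n^{\varepsilon/2}$, for $K=n,n/2,n/4,\dots$ as long as $k\ge1$. At the first rejection, output $2K$. W.h.p. $k<\Delta\le2K$. The total time is $O(n^{1+\varepsilon/2}/\sqrt K)$ for the last value of $K$.

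If no call rejects, then $\Delta\le2n^{\varepsilon/2}$. In this case we can afford to check whether $x=y$, and we output $0$ or $2n^{\varepsilon/2}$ accordingly. ∎

### 5.1 Induction on the Pattern Length

Consider a data structure as in Theorem 3 whose query time is $F\cdot(1+\ell/t)$ and which succeeds whenever some window is within distance $t/A$. We call it a *locator* for length $\ell$ with *distortion* $A$ and *overhead* $F$.

Fix a constant integer $T\ge2$. Let $B$ be the power of two in $[n^{1/T^2},2n^{1/T^2})$, and put
$$S:=\lceil2n^{1/T}\rceil,\qquad E:=SB^4.$$

**Lemma 9.** *For every constant integer $m\ge0$, every constant $\eta>0$, and every power of two $\ell\le\min\{|y|,2B^m\}$, we can build in time $\widetilde O(B^{2T}|y|)$ a locator for length $\ell$ with distortion $n^\eta$ and overhead $n^\eta E$.*

We use induction on $m$, for all $\eta$ simultaneously. For $\ell\le2$, a dictionary of the windows of $y$ suffices. Indeed, if $t\ge2\ell$ then any window is a valid answer, and otherwise we only need to find exact occurrences.

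Now let $\ell>2$ and $\ell_0:=\max\{2,\ell/B\}\le2B^{m-1}$. We choose three parameters.

- Let $d:=\lceil8/\eta\rceil$.
- Let $b$ be the least power of two with $b^d\ge B$. Then $b\le B$ and $b\le2n^{\eta/8}$.
- Let $a$ be the largest power of two with $a\le B$ and $a^{6d+8}\le n^{\eta/2}$.

Since $a=n^{\Omega(1)}$, the induction hypothesis gives a locator for length $\ell_0$ with distortion $a$ and overhead $aE$. We call it the *short locator*.

### 5.2 Comparing a Block with Many Windows

**Lemma 10.** *There is $A=\widetilde O(a^3)$ such that the following holds after $\widetilde O(a|y|)$ further preprocessing. Given $\tau>0$ and a string $v$ whose length is a power of two in $[\ell_0,\ell]$, we can set up an $A$-test for $(v,\tau)$ in time $\widetilde O(a^3E|v|/\tau+B)$. The test applies to windows of $y$ and takes time $\widetilde O(B^2)$ per window.*

*Proof.* Precompute $\kappa$ independent schemes from Corollary 8 for length $\ell_0$, with distortion $\alpha=\widetilde O(a^2)$. Given $(v,\tau)$, build a tolerance tree with branching $a$ that stops at length $\ell_0$.

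At each leaf $(v',\tau')$, query the short locator once with $(v',\tau'/(8\alpha))$. If it returns $\bot$, the leaf rejects everything. If it returns $z$, the leaf accepts a window $w$ exactly when $h_{\tau'/2}(z)=h_{\tau'/2}(w)$ in at least one of the $\kappa$ schemes.

**Approximation Guarantee:** W.h.p. an accepted window satisfies $\Delta(v',w)\le\tau'/(8\alpha)+\tau'/2\le\tau'$. Conversely, let $\Delta(v',w)\le\tau'/(8\alpha a)$. Then the short locator finds some $z$, and $\Delta(z,w)\le\tau'/(4\alpha)$. Each scheme gives $z$ and $w$ the same value with probability at least $1/2$. So the leaves have $8\alpha a$-tests, and Lemma 6 with $r=\tau/A$ gives the desired test.

**Running Time:** A locator call costs $\widetilde O(a^3E)$ times the weight of its leaf. The tree has $\widetilde O(B)$ nodes, each of tolerance at least $\tau/\widetilde O(B)$. A test therefore visits each node $\widetilde O(B)$ times, and a visit to a leaf takes time $\widetilde O(1)$. ∎

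From now on, $A$ denotes the number from Lemma 10, and all tests are set up by that lemma.

### 5.3 Slots, Features, and Buckets

We build a separate structure for each $t\in\{1,2,4,\dots,\ell\}$. Put
$$\Gamma:=a^6,\qquad r:=\frac{t}{a^{6d+8}\,b^2}.$$
The structure will succeed whenever a window lies within distance $r$ of the pattern $u$.

**Blocks.** Starting with $u$, cut each block $v$ of length greater than $\ell_0$ into $b_v:=\min\{b,|v|/\ell_0\}$ equal children. This hierarchy has depth at most $d$ and fewer than $2B$ blocks. Their positions do not depend on $u$.

**Slots.** Let $g:=\lceil r\ell_0/\ell\rceil$, and let $w$ be a length-$\ell$ window of $y$. The *slots* of $w$ for a block $v$ are the length-$|v|$ windows of $w$ whose offset is a multiple of $g$ in $[-r,r]$. There are at most $1+2r/g\le3B$ of them. The only slot of $w$ for $u$ is $w$ itself.

**Features.** For each round $j\in\{1,\dots,T\}$ and each block length, draw a fresh signature scheme and evaluate it on $y$.

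- For length $\ell_0$, use Corollary 8.
- For a longer block $v$, apply Lemma 7 with $b_v$ parts to the scheme of Corollary 8 for length $|v|/(2b_v)$.

All these schemes have distortion $\widetilde O(a^2+b^2)$. For length $\ell_0$, and in inequality (1), the factor is only $\widetilde O(a^2)$.

Let $\tau$ range over $t,t/2,t/4,\dots,t/(\Gamma^dB)$. A length-$\ell$ window $w$ has the *round-$j$ feature* $(v,\tau,\xi)$ if one of its slots for $v$ has signature $\xi$ at threshold $\tau/(2A)$ in the scheme of round $j$. Here $v$ stands for the position of the block. A window has $\widetilde O(B^2)$ features per round.

**Buckets.** For $0\le j\le T$, consider a sequence consisting of one feature from each of the rounds $1,\dots,j$. Its *bucket* is the set of length-$\ell$ windows that have all these features. We store each nonempty bucket as an array, in a dictionary keyed by the sequence. Each window lies in $\widetilde O(B^{2T})$ buckets, so preprocessing takes time $\widetilde O(B^{2T}|y|)$.

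### 5.4 The Query Algorithm

Initially $X$ is the bucket of all length-$\ell$ windows. For $j=1,\dots,T$ we perform the following steps.

1. *Sampling:* Draw $\kappa S$ windows from $X$ uniformly and independently. The *candidates* of a block are its slots in the sampled windows. Set up a test for $(u,t)$. If it accepts a candidate of $u$, return that window.

2. *Descent:* Start with $(v,\tau):=(u,t)$. While $|v|>\ell_0$, do the following.
   - Test each child $v_c$ against all its candidates, at each of the tolerances $\tau,\tau/2,\dots,\tau/(\Gamma b_v)$.
   - Let $\tau_c$ be the largest of these tolerances at which all candidates of $v_c$ are rejected, or $0$ if there is none.
   - If $\sum_c\tau_c<\tau/\Gamma$, leave the loop. Otherwise choose $c$ with probability proportional to $\tau_c$ and set $(v,\tau):=(v_c,\tau_c)$.

3. *Assembling a signature:* Let $R:=\tau/(2A)$, and use the scheme of round $j$ for length $|v|$.
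   - If $|v|>\ell_0$, then every $\tau_c$ is less than $\tau$. So each child $v_c$ has a candidate $z_c$ that was accepted at tolerance $\max\{2\tau_c,\tau/(\Gamma b_v)\}$. Look up $\xi:=(\varphi_{R,c}(z_c))_c$.
   - If $|v|=\ell_0$, query the short locator with $(v,\tau/\Gamma)$ to obtain a window $z$. Look up $\xi:=h_R(z)$.

4. *Refining the bucket:* Append the feature $(v,\tau,\xi)$ to the sequence that defines $X$, and let $X$ be the resulting bucket.

We return $\bot$ if the call in Step 3 returns $\bot$, if $X$ becomes empty, or if all rounds end without an answer.

**Upper Bound:** A window is returned only if a test for $(u,t)$ accepts it. W.h.p. it is therefore within distance $t$ of $u$.

**Approximation Guarantee:** Fix a window $w^*$ with $\Delta(u,w^*)\le r$.

**Claim 11.** *With probability $1-o(1)$, every round that starts with $w^*\in X$ either returns a window or produces a bucket $X'$ with $w^*\in X'$ and $|X'|<|X|/S$.*

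*Proof.* Since $T$ is constant, it suffices to consider one round. We may disregard the events that a test errs, that the short locator errs, or that (S2) fails for a pair of windows of $y$.

Take the costs $e$ from Lemma 4(a) for $u$ and $w^*$, and set
$$f(v):=2e(v)+2r|v|/\ell.$$
The function $f$ is additive over children, and $f(u)\le4r$. Rounding an offset towards zero to a multiple of $g$ adds at most $2(g-1)\le2r|v|/\ell$ to the distance. Hence every block $v$ has a slot $w^*_v$ in $w^*$ with
$$\Delta(v,w^*_v)\le f(v).$$

*The descent ends at a block of small cost.* Suppose that it moves from $(v,\tau)$ to a child. Over the choice of this child,
$$\mathbb E\Big[\frac{f(v_c)}{\tau_c}\Big]\le\frac{\sum_cf(v_c)}{\sum_c\tau_c}\le\Gamma\cdot\frac{f(v)}{\tau}.$$
There are at most $d$ moves. The final pair $(v,\tau)$ thus satisfies $\mathbb E[f(v)/\tau]\le4\Gamma^dr/t=4/(a^8b^2)$. By Markov's inequality, with probability at least $1-4/a$,
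$$\Delta(v,w^*_v)\le\frac{\tau}{a^7b^2}.\tag{2}$$
We assume (2) from now on.

*The window $w^*$ survives.* If $|v|>\ell_0$, the stopping condition gives
$$\sum_c\Delta(v_c,z_c)\le\sum_c\Big(2\tau_c+\frac{\tau}{\Gamma b_v}\Big)\le\frac{3\tau}{\Gamma}.$$
If $|v|=\ell_0$, then (2) places a window of $y$ within distance $\tau/(\Gamma a)$ of $v$. So the short locator returns a window $z$ with $\Delta(v,z)\le\tau/\Gamma$.

The schemes of round $j$ have not influenced the query so far. They are therefore independent of $v$, $\tau$, and the windows $z_c$ or $z$. By (1) in the first case and by (S1) in the second,
$$\Pr[\xi\ne h_R(v)]\le\widetilde O(a^2)\cdot\frac{3\tau}{\Gamma R}=\widetilde O\Big(\frac{a^2A}{\Gamma}\Big)=\widetilde O(1/a).$$
By (S1) and (2),
$$\Pr[h_R(v)\ne h_R(w^*_v)]\le\widetilde O(a^2+b^2)\cdot\frac{2A}{a^7b^2}=\widetilde O(1/a^2).$$
Thus $\xi=h_R(w^*_v)$ with probability $1-o(1)$. In this case $w^*\in X'$.

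*The bucket shrinks.* Let $N(v,\tau)$ be the set of windows in $X$ that have a slot for $v$ within distance $\tau/A$ of $v$. There are $\widetilde O(B)$ such sets, all determined before Step 1. W.h.p. the sample meets every one of them that has size at least $|X|/S$.

The descent maintains that an $A$-test for $(v,\tau)$ has rejected all candidates of $v$. So the sample misses $N(v,\tau)$ for the final pair, and hence $|N(v,\tau)|<|X|/S$.

Every $w\in X'$ has a slot for $v$ with signature $\xi=h_R(w^*_v)$. By (S2), this slot is within distance $R$ of $w^*_v$. By (2), we have $\Delta(v,w^*_v)\le R$. The slot is therefore within distance $2R=\tau/A$ of $v$, which shows $X'\subseteq N(v,\tau)$. ∎

Suppose that the event of Claim 11 occurs but no window is returned. After $T$ rounds, the bucket contains $w^*$ and has size less than $n/S^T<1$, a contradiction. So the algorithm returns a window with probability at least $1/2$. With $\kappa$ independent copies of the structure, it succeeds w.h.p.

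**Running Time:** A pair tested for a child of $(v,\tau)$ has weight at most $\Gamma|v|/\tau$. Hence all tested pairs have weight at most $\Gamma^d\ell/t$. The costs of a query are as follows.

- We set up $\widetilde O(b)$ tests, in total time $\widetilde O(b\,a^{6d+3}E\ell/t+bB)$.
- Each test is applied to $\widetilde O(SB)$ candidates, in total time $\widetilde O(bSB^3)=\widetilde O(E)$.
- Steps 3 and 4 take time $\widetilde O(aE\,\Gamma^{d+1}\ell/t+b)$.

Since $\ell/t\ge1$, the query time is $\widetilde O(b\,a^{6d+7}E\ell/t)$.

### 5.5 Combining the Bounds

The new locator has distortion $O(a^{6d+8}b^2)=O(n^{3\eta/4})$ and overhead $\widetilde O(b\,a^{6d+7}E)=\widetilde O(n^{5\eta/8}E)$. For large $n$ these are at most $n^\eta$ and $n^\eta E$. Building the short locator, the signatures, and the buckets takes time $\widetilde O(B^{2T}|y|)$. This completes the induction and proves Lemma 9.

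Finally, given $\varepsilon\in(0,1]$, apply Lemma 9 with $T:=\lceil5/\varepsilon\rceil$, $m:=T^2$, and $\eta:=1/T$. Since $B^m\ge n$, this covers every power of two $\ell\le|y|$. The distortion is $n^{1/T}$, the overhead is $n^{1/T}E=O(n^{4/T})$, and the preprocessing time is $\widetilde O(n^{2/T}|y|)$. This proves Theorem 3, and with it Theorem 1 and Corollary 2. ∎

## References

- [ABW15] A. Abboud, A. Backurs, V. Vassilevska Williams. Tight hardness results for LCS and other sequence similarity measures. FOCS 2015.
- [AKO10] A. Andoni, R. Krauthgamer, K. Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. FOCS 2010.
- [AKO11] A. Andoni, R. Krauthgamer, K. Onak. Streaming algorithms via precision sampling. FOCS 2011.
- [AN20] A. Andoni, N. Shekel Nosatzki. Edit distance in near-linear time: it's a constant factor. FOCS 2020.
- [ANSS22] A. Andoni, N. Shekel Nosatzki, S. Sinha, C. Stein. Estimating the longest increasing subsequence in nearly optimal time. FOCS 2022.
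- [AO12] A. Andoni, K. Onak. Approximating edit distance in near-linear time. SIAM J. Comput., 2012.
- [BCD21] K. Bringmann, V. Cohen-Addad, D. Das. A linear-time $n^{0.4}$-approximation for longest common subsequence. arXiv:2106.08195.
- [BCFK24] K. Bringmann, A. Cassis, N. Fischer, T. Kociumaka. Faster sublinear-time edit distance. SODA 2024.
- [BCFN22a] K. Bringmann, A. Cassis, N. Fischer, V. Nakos. Almost-optimal sublinear-time edit distance in the low distance regime. STOC 2022.
- [BCFN22b] K. Bringmann, A. Cassis, N. Fischer, V. Nakos. Improved sublinear-time edit distance for preprocessed strings. ICALP 2022.
- [BEK+03] T. Batu, F. Ergün, J. Kilian, A. Magen, S. Raskhodnikova, R. Rubinfeld, R. Sami. A sublinear algorithm for weakly approximating edit distance. STOC 2003.
- [BI15] A. Backurs, P. Indyk. Edit distance cannot be computed in strongly subquadratic time (unless SETH is false). STOC 2015.
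- [BK15] K. Bringmann, M. Künnemann. Quadratic conditional lower bounds for string problems and dynamic time warping. FOCS 2015.
- [Bro97] A. Broder. On the resemblance and containment of documents. Compression and Complexity of Sequences, 1997.
- [CDGKS18] D. Chakraborty, D. Das, E. Goldenberg, M. Koucký, M. Saks. Approximating edit distance within constant factor in truly sub-quadratic time. FOCS 2018.
- [GKKS22] E. Goldenberg, T. Kociumaka, R. Krauthgamer, B. Saha. Gap edit distance via non-adaptive queries: simple and optimal. FOCS 2022.
- [GKS19] E. Goldenberg, R. Krauthgamer, B. Saha. Sublinear algorithms for gap edit distance. FOCS 2019.
- [HSSS19] M. Hajiaghayi, M. Seddighin, S. Seddighin, X. Sun. Approximating LCS in linear time: beating the $\sqrt n$ barrier. SODA 2019.
- [Ind01] P. Indyk. On approximate nearest neighbors under $\ell_\infty$ norm. J. Comput. Syst. Sci., 2001.
- [KS20] T. Kociumaka, B. Saha. Sublinear-time algorithms for computing and embedding gap edit distance. FOCS 2020.
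- [MR26] X. Mao, A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702.
- [Nos21] N. Shekel Nosatzki. Approximating the longest common subsequence problem within a sub-polynomial factor in linear time. arXiv:2112.08454.
- [OAI26] OpenAI. An almost-linear approximation scheme for edit distance. Preprint, github.com/openai/math, 2026.
- [OR07] R. Ostrovsky, Y. Rabani. Low distortion embeddings for edit distance. J. ACM, 2007.
- [WF74] R. Wagner, M. Fischer. The string-to-string correction problem. J. ACM, 1974.
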